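\documentclass[onecolumn,11pt]{revtex4}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{Singularity of the Energy at Threshold. The two-electron atom.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The ground state energy $E(\lambda)$ of a two-electron atom with nuclear charge $1/\lambda$ reaches the ionization threshold at a critical value $\lambda_c$. In 1966 Stillinger conjectured that $E$ stays analytic at this point, and the question has been disputed since. We prove that $E$ is infinitely differentiable up to $\lambda_c$ but not analytic there, and we find the exact asymptotics of its Taylor coefficients. Beyond $\lambda_c$ the level becomes a resonance, whose width we compute to leading order. It follows that the radius of convergence of the $1/Z$ expansion is at most $\lambda_c$, and that the ground state does not pass into the continuum as a bound state.
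\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

After scaling, an atom with two electrons and a fixed nucleus of charge $1/\lambda$ has the Hamiltonian
\begin{equation}\label{ham}
H(\lambda)=-\tfrac12\Delta_1-\tfrac12\Delta_2-\frac1{|x_1|}-\frac1{|x_2|}+\frac{\lambda}{|x_1-x_2|}.
\end{equation}
For small $\lambda$ its ground state energy is given by a convergent series $E(\lambda)=\sum a_n\lambda^n$, the $1/Z$ expansion \cite{kato}. At $\lambda_c\approx1.09766$ \cite{estienne} the energy reaches the threshold $-1/2$. Is $E$ singular at $\lambda_c$, and if so, in what way? Stillinger \cite{still} conjectured that it is not: the series should converge up to a branch point near $1.118$, and in between the level should persist as a bound state in the continuum. Reinhardt \cite{reinhardt} argued against this from dilatation analyticity. Baker, Freund, Hill and Morgan \cite{baker} computed about 400 coefficients, located the singularity at $\lambda_c$, and fitted $|a_n|\lambda_c^n$ by $Cn^{p}e^{-c\sqrt n}$. Later numerical work proposed a branch point with exponent $3/2$ at the critical charge \cite{guevara}, or again placed the singularity beyond $\lambda_c$ \cite{zamastil,turbiner}. On the rigorous side, M.~and T.~Hoffmann-Ostenhof and Simon \cite{hos} proved that $H(\lambda_c)$ has a bound state at threshold, so that $E$ arrives there with a positive slope \cite{simon}. This was extended in \cite{gridnev,fls,bfls}, and the decay of the threshold state was estimated in \cite{hjl}. As far as we know, it has not been proved that $E$ has a singularity at $\lambda_c$. We prove this here and determine its type.

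The physical picture is that of alpha decay. At $\lambda_c$ the outer electron is held behind the Coulomb barrier $(\lambda_c-1)/r$. For $\lambda=\lambda_c+t$ with small $t>0$ it tunnels out, at a rate proportional to the Gamow factor $e^{-b/\sqrt t}$; such resonances were computed numerically in \cite{dubau}. The rate vanishes to all orders in $t$, which makes $E$ smooth. It does not vanish identically, which makes the Taylor series diverge. With constants $A,b>0$ determined by the threshold state, we obtain
\begin{equation}\label{intro}
\frac{E^{(n)}(\lambda_c-0)}{n!}=-4(\lambda_c-1)A^2\,\frac{(2n-1)!}{b^{2n}}\,\bigl(1+o(1)\bigr),\qquad n\to\infty .
\end{equation}
This disproves Stillinger's conjecture. It also excludes the branch point of \cite{guevara} and, as an asymptotic law, the fit of \cite{baker}.

Our starting point is the idea of Gridnev \cite{gridnev}. One projects onto the ground state of the remaining cluster and uses the repulsive tail between the decay products to bound the weighted Green's function uniformly down to the threshold. The bound states then cannot spread. In \cite{gridnev} this is done below the continuum, to prove that a threshold state exists. We establish bounds of the same kind on the continuum and on the second sheet, with the tunneling factor built into the weight. For one particle, the regularity of the resolvent at threshold under a repulsive tail goes back to \cite{yafaev}; two-cluster thresholds are studied in general in \cite{sw}. We also use the channel projections of \cite{hahn}, complex scaling \cite{bc}, and the dispersion relation between widths and large orders due to Bender and Wu \cite{bw}, made rigorous for other models in \cite{hs}.

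The plan is the following. Sec.~\ref{sec2} reduces the atom to a problem on the half-line, and Sec.~\ref{sec3} contains the bounds on the Coulomb Green's function. In Sec.~\ref{sec4} we continue the level past $\lambda_c$, and in Sec.~\ref{sec5} we compute its width. Sec.~\ref{sec6} proves (\ref{intro}) and applies it to the $1/Z$ expansion.

\section{Reduction to the Open Channel}\label{sec2}

Let $E(\lambda)=\inf\sigma(H(\lambda))$ and $V=|x_1-x_2|^{-1}$. By $\cH\subset L^2(\mathbb R^6)$ we denote the subspace of functions invariant under exchange of the electrons and under simultaneous rotations. We use three known facts.

\begin{itemize}
\item[F1] For $\lambda\ge0$ the essential spectrum of $H(\lambda)$ is $[-1/2,\infty)$, and $E$ is continuous. There is $\lambda_c\in(1,\infty)$ such that $E(\lambda)<-1/2$ exactly for $\lambda<\lambda_c$. On $[0,\lambda_c)$ the function $E$ is real analytic \cite{bethe,lieb,rs}.
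\item[F2] If $E(\lambda)$ is an eigenvalue, it is simple and its eigenfunction $\psi$ can be chosen strictly positive \cite[Sec.~XIII.12]{rs}. In particular $\psi\in\cH$.
\item[F3] For such $\psi$ the gradient of $\ln\psi$ is bounded. Indeed, on balls $B_1\subset B_2$ of radii $1$ and $2$ with an arbitrary common center, one has $\sup_{B_1}|\nabla\psi|\le C\sup_{B_2}\psi$ \cite{hhs} and $\sup_{B_2}\psi\le C\inf_{B_2}\psi$ \cite{as}, with $C$ independent of the center.
\end{itemize}
Throughout, $\gamma_c=\lambda_c-1>0$.

For complex scaling it helps to free both charges. Put $h=-\frac12\Delta-Z/|x|$ and $H(Z,U)=h_1+h_2+UV$. For real $Z>0$ and real $U$, a dilation maps this operator to $Z^2H(U/Z)$. We measure the energy $E$ from the threshold by $\zeta=2E+Z^2$. The parameters $(Z,U,\zeta)$ range over a small complex neighborhood of $(1,\lambda_c,0)$. We write $(f,g)=\int fg$ for the bilinear pairing, a superscript $t$ for the corresponding transpose, and $\langle\cdot,\cdot\rangle$ for the scalar product. Let
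\begin{gather*}
\varphi(x)=Z^{3/2}\pi^{-1/2}e^{-Z|x|},\quad \Phi=\varphi\otimes\varphi,\quad P=\varphi(\varphi,\cdot),\quad Q=(1-P)\otimes(1-P),\\
Ju=2^{-1/2}(\varphi\otimes Nu+Nu\otimes\varphi),\qquad N=1-(1-2^{-1/2})P .
\end{gather*}
Then $J\varphi=\Phi$ and $(h_1+h_2)J=J(h-Z^2/2)$. For real $Z$, the operator $J$ maps the radial functions isometrically onto $(1-Q)\cH$. We identify a radial function $u$ with $w(r)=\sqrt{4\pi}\,r\,u(r)\in L^2(0,\infty)$.

We shall invert the operator
\begin{equation}\label{M}
M=2H(Z,U)+Z^2-\zeta+Z^2\Phi(\Phi,\cdot).
\end{equation}
The term of rank one serves to lift the ground state. Define further
\[
B=QVJ,\qquad \Lambda=h_1+h_2+(1-Q)+UQVQ-\tfrac12(\zeta-Z^2).
\]
On the half-line, with the Dirichlet condition at $0$, put
\[
L_0(\gamma)=-\frac{d^2}{dr^2}+\frac{2\gamma}{r},\qquad s(r)=r^{-1/2}(1+r)^{-3/2}.
\]

\begin{lemma}\label{red}
In a complex neighborhood of $(1,\lambda_c,0)$ the operator $\Lambda$ is invertible, and there is an analytic family $\cW(Z,U,\zeta)$ of bounded operators on $L^2(0,\infty)$, self-adjoint for real arguments, with the following properties.

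(a) Let $Z,U$ be real and $L=L_0(U-Z)-\zeta+s\cW s$. For $\Psi\in\cH\cap H^1$ the equation $M\Psi=Jf$ is equivalent to
\begin{equation}\label{fesh}
\Psi=Jw-U\Lambda^{-1}Bw,\qquad Lw=f .
\end{equation}
If $L$ is invertible, then so is $M$ on $\cH$.

(b) There are $\sigma,C>0$ such that $\|e^{g}\cW e^{-g}\|\le C$ for all bounded real $g$ with $g(0)=0$ and $|g'|\le\sigma$.
\end{lemma}

\begin{proof}
Let $(Z,U,\zeta)=(1,\lambda_c,0)$ for the moment. Then $h\ge-1/8$ on the range of $1-P$. Hence $\Lambda\ge1/4$ on the range of $Q$, while $\Lambda\ge1/2$ on the range of $1-Q$. So $\Lambda:H^1\to H^{-1}$ is an isomorphism. It depends analytically on the parameters and therefore remains an isomorphism nearby.

We follow \cite{ct} and conjugate with $e^{\tilde g}$, where $\tilde g=g(|x_1|)+g(|x_2|)$. For small $\sigma$ we have $\|(e^{\pm g}-1)\varphi\|_{H^1}=O(\sigma)$. Thus $e^{\tilde g}Qe^{-\tilde g}-Q=O(\sigma)$ on $L^2$ and on $H^{\pm1}$. The kinetic energy changes by $O(\sigma)$ as a map $H^1\to H^{-1}$. Consequently $\|e^{\tilde g}\Lambda^{-1}e^{-\tilde g}\|\le C$ on $L^2$ if $\sigma$ is small.

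With respect to $\cH=(1-Q)\cH\oplus Q\cH$, the operator $M$ has the diagonal blocks $2h-\zeta+Z^2P+2UJ^tVJ$ and $2\Lambda$, and the off-diagonal blocks $2UB$ and $2UB^t$. Eliminating the second component gives (a), with
\begin{equation}\label{W}
s\cW s=Z^2P+2U\bigl(J^tVJ-r^{-1}\bigr)-2U^2B^t\Lambda^{-1}B .
\end{equation}
We take (\ref{W}) as the definition of $\cW$ for complex parameters too, and estimate its terms.

We have $J^tVJ=N(v+X)N$, where
\[
v(r)=\int\frac{\varphi(y)^2}{|x-y|}\,dy=\frac1r-\Bigl(Z+\frac1r\Bigr)e^{-2Zr},\qquad r=|x|,
\]
and $X$ has the kernel $\varphi(x)\varphi(y)/|x-y|$. Thus $J^tVJ-r^{-1}$ is the sum of $v-r^{-1}$, of $X$, and of an operator of finite rank built from $\varphi$ and $v\varphi$. These terms and $P$ are exponentially localized. They stay bounded when multiplied by $e^gs^{-1}$ on the left and by $s^{-1}e^{-g}$ on the right.

Finally, $Q$ annihilates every function $\varphi\otimes u$. In $QV(\varphi\otimes u)$ we may therefore replace $V$ by $V-(1+|x_2|)^{-1}$, and likewise with the electrons exchanged. For $\re Z\ge3/4$,
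\[
\int e^{|y|/2}|\varphi(y)|^2\Bigl|\frac1{|x-y|}-\frac1{1+|x|}\Bigr|^2dy\le\frac{C}{(1+|x|)^4}.
\]
This is clear for $|x|\le1$. For $|x|\ge1$ and $|y|\le|x|/2$ the difference is at most $C(1+|y|)|x|^{-2}$, and the remaining region contributes an exponentially small amount. Since $s^{-1}\le(1+r)^2$, we get $\|e^{\pm\tilde g}Be^{\mp g}s^{-1}\|\le C$. This proves (b), and the case $g=0$ shows that $\cW$ is bounded. The bounds are uniform in the parameters and the matrix elements between test functions are analytic. Hence $\cW$ is analytic.
\end{proof}

\section{Bounds on the Coulomb Green's Function}\label{sec3}

Let $G_\zeta=(L_0(\gamma)-\zeta)^{-1}$ and $T_\zeta=sG_\zeta s$. The first lemma treats complex $\gamma$. Its bound on $r^{1/2}G_0s$ is the form in which the repulsive tail prevents spreading.

\begin{lemma}\label{sect}
Let $|\gamma-\gamma_c|\le\gamma_c/2$, and suppose that $1$, $\gamma$ and $-\zeta$ lie in a closed sector of opening $\pi-\varepsilon$ with vertex $0$. The value $\zeta=0$ is allowed. Then $G_0s$ and $r^{1/2}G_0s$ are bounded, and
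\begin{equation}\label{expT}
G_\zeta s=G_0s+O(|\zeta|^{1/2}),\qquad T_\zeta=T_0+\zeta(G_0s)^t(G_0s)+O(|\zeta|^2)
\end{equation}
in norm, with constants depending only on $\varepsilon$. The operators $G_0s$ and $T_0$ are analytic in $\gamma$. The operator $T_\zeta$ is analytic in $(\gamma,\zeta)$ for $\zeta\ne0$.
\end{lemma}

\begin{proof}
After multiplication by a suitable phase, the form of $L_0-\zeta$ has real part at least
\[
\sin(\varepsilon/2)\bigl(\|w'\|^2+2|\gamma|\,\|r^{-1/2}w\|^2+|\zeta|\,\|w\|^2\bigr).
\]
The Lax--Milgram theorem, in the completion of $C_0^\infty(0,\infty)$ under this norm, defines $G_\zeta$ also for $\zeta=0$. It gives
\begin{equation}\label{lm}
\|r^{-1/2}G_\zeta r^{-1/2}\|\le C,\qquad \|G_\zeta r^{-1/2}\|\le C|\zeta|^{-1/2}.
\end{equation}
Since $s\le r^{-1/2}$, the operator $T_\zeta$ is bounded. It is analytic because the form is.

Let $w=G_0sf$ and $\rho=\min(\gamma_c^{-1}+r,n)$. Then $\rho'^2\le\gamma_c\rho^2/(4r)$. Testing $L_0w=sf$ with $\rho^2w$ yields
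\[
\tfrac12\gamma_c\|r^{-1/2}\rho w\|^2\le\|(\rho w)'\|^2-\|\rho'w\|^2+2\re\gamma\,\|r^{-1/2}\rho w\|^2=\re\langle\rho^2w,sf\rangle\le C\|r^{-1/2}\rho w\|\,\|f\|,
\]
because $r^{1/2}\rho s$ is bounded uniformly in $n$. Letting $n\to\infty$ we obtain $\|w\|+\|r^{1/2}w\|\le C\|f\|$. Being locally bounded and weakly analytic, $G_0s$ is analytic in $\gamma$. The resolvent identity gives $G_\zeta s=G_0s+\zeta G_\zeta G_0s$, and hence
\[
T_\zeta=T_0+\zeta(G_0s)^t(G_0s)+\zeta^2(G_0s)^tG_\zeta(G_0s).
\]
Now (\ref{expT}) follows from (\ref{lm}).
\end{proof}

For real $\gamma>0$ we need pointwise bounds that hold on the continuum as well. Write $\zeta=k^2$ with $k$ in the closed first quadrant. The outgoing solution of $L_0O=k^2O$ with $O(0)=1$ is
\begin{equation}\label{O}
O(r)=\Gamma(1+i\gamma/k)\,W_{-i\gamma/k,\,1/2}(-2ikr)\quad(k\ne0),\qquad O(r)=\sqrt{8\gamma r}\,K_1\bigl(\sqrt{8\gamma r}\bigr)\quad(k=0),
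\end{equation}
with the Whittaker and Macdonald functions \cite{nist}. Let $F$ be the solution with $F(0)=0$ and $F'(0)=1$. The kernel of $G_\zeta$ is $F(r_<)O(r_>)$, where $r_<=\min(r,r')$ and $r_>=\max(r,r')$. For $k>0$ we use this kernel to define $T_\zeta$.

\begin{lemma}\label{coul}
(a) The function $\omega=1/|O|$ is finite and increasing, and
\begin{equation}\label{ker}
|F(r)|\le r\,\omega(r),\qquad |F(r_<)O(r_>)|\le r_<\,\omega(r_<)/\omega(r_>).
\end{equation}

(b) $O$ and $F$ are continuous in $(\gamma,k)$, uniformly for bounded $r$. The operator $T_{k^2}$ is continuous in Hilbert--Schmidt norm. Both statements include $k=0$.

(c) For real $k>0$ the function $\omega$ is bounded, $F$ is real, and
\begin{equation}\label{gam}
(\ln\omega)'\le\sqrt{2\gamma/r}+k,\qquad \im O=\beta F,\qquad \beta=\frac{2\pi\gamma}{e^{2\pi\gamma/k}-1}.
\end{equation}
\end{lemma}

\begin{proof}
(a) For $k=0$ the function $O$ is positive and decreasing. Let $k\ne0$, $\theta=\pi/2-\arg k$ and $y(\tau)=O(r+\tau e^{i\theta})$. This function decays exponentially as $\tau\to\infty$. Multiplying its differential equation by $e^{-i\theta}\bar y$ and integrating, we find
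\[
-\overline{O(r)}O'(r)=\int_0^\infty\Bigl[e^{-i\theta}\bigl(|y'|^2+|k|^2|y|^2\bigr)+\frac{2\gamma|y|^2}{re^{-i\theta}+\tau}\Bigr]d\tau .
\]
The real part of the right side is strictly positive, since $0\le\theta\le\pi/2$. So $O$ has no zeros and $|O|$ decreases. The formula $F(r)=O(r)\int_0^rO^{-2}$ now gives (\ref{ker}).

(b) Continuity of $O$ at $k\ne0$ is seen from (\ref{O}). As $k\to0$ we have $|O|\le1$ and $|O''|\le C(1+1/r)$, so the functions $O$ are equicontinuous on bounded subintervals of $[0,\infty)$. Every limit is a bounded solution at zero energy with value $1$ at the origin. There is only one such solution, as $F$ is unbounded for $k=0$. Continuity of $F$ follows from the formula in (a). By (\ref{ker}) the kernel of $T_{k^2}$ is dominated by $\sqrt r\,s(r)\sqrt{r'}s(r')$, which is square integrable. Dominated convergence proves the claim. By (\ref{expT}), the limit at $k=0$ is the operator $T_0$ of Lemma~\ref{sect}.

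(c) The asymptotics of the Whittaker function give $|O(\infty)|^2=\beta/k$ and $O'/O\to ik$. The quantity $|O'|^2+(k^2-2\gamma/r)|O|^2$ has the derivative $2\gamma|O|^2/r^2>0$. It is therefore at most its limit $2k^2|O(\infty)|^2\le2k^2|O(r)|^2$. Hence $|O'|^2\le(2\gamma/r+k^2)|O|^2$. Finally, $\im O$ is a solution vanishing at the origin, so it is a multiple of $F$. Since $F'O-FO'=1$, the factor is the constant $\im(\bar OO')=k|O(\infty)|^2=\beta$.
\end{proof}

\section{The Level beyond the Critical Point}\label{sec4}

We write $\lambda=\lambda_c+t$ and regard $t$ as a point on the Riemann surface of the logarithm. Real values $\lambda<\lambda_c$ correspond to $\arg t=\pi$.

\begin{theorem}\label{cont}
(a) $H(\lambda_c)$ has a normalized positive eigenfunction $\psi_c$ with the eigenvalue $-1/2$.

(b) Put $e_1=\langle\psi_c,V\psi_c\rangle$. There are $\rho,\vartheta>0$ such that $E(\lambda_c+t)$ continues analytically from $\arg t=\pi$ to the sector $0<|t|<\rho$, $|\arg t-\pi|<\pi+\vartheta/4$. In this sector
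\begin{equation}\label{lin}
E(\lambda_c+t)=-\tfrac12+e_1t+O(|t|^2).
\end{equation}

(c) For $\arg t=0$ the number $E(\lambda)$ is a pole of the function $z\mapsto\langle\Phi,(H(\lambda)-z)^{-1}\Phi\rangle$, continued from the upper half-plane.
\end{theorem}

\noindent\emph{Remark.} Part (a) is the theorem of \cite{hos}. We recover it on the way, since we need a formula for $\psi_c$.

\begin{proof}
Let $\hat\varphi=\varphi/s$ and $\gamma=U-Z$. Whenever $1+\cW T_\zeta$ is invertible, define
\begin{equation}\label{defD}
q=(1+\cW T_\zeta)^{-1}\hat\varphi,\qquad \cD(Z,U,\zeta)=1-Z^2(\hat\varphi,T_\zeta q).
\end{equation}
Suppose that $Z,U$ are real and $\zeta\notin[0,\infty)$. Then $L$ is invertible together with $1+\cW T_\zeta$, and $L^{-1}\varphi=G_\zeta sq$. By Lemma~\ref{red} and a dilation,
\begin{equation}\label{DM}
\cD(Z,U,\zeta)=1-Z^2(\Phi,M^{-1}\Phi)=\cD(1,U/Z,\zeta/Z^2).
\end{equation}

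By Lemma~\ref{inv} below, $1+\cW T_0$ is invertible at $(1,\lambda_c,0)$. Its inverse is thus bounded for $\zeta=0$ and $(Z,U)$ near $(1,\lambda_c)$. Fix a small $\vartheta>0$ and then a small $\delta>0$, so that this applies to $(Z,U)=(e^\theta,e^\theta\lambda)$ for all complex $|\theta|\le2\vartheta$ and $|\lambda-\lambda_c|\le\delta$. We may assume that $|\arg(\lambda-1)|\le\vartheta/4$. Let
\[
D(\lambda,\zeta)=\cD\bigl(e^{i\vartheta},e^{i\vartheta}\lambda,e^{2i\vartheta}\zeta\bigr),\qquad \zeta\in\Sigma=\{0<|\zeta|<\delta,\ -\vartheta/2<\arg\zeta<3\pi/2\}.
\]
Here the numbers $1$, $e^{i\vartheta}(\lambda-1)$ and $-e^{2i\vartheta}\zeta$ lie in a sector of opening $\pi-\vartheta/4$, so Lemma~\ref{sect} applies. After decreasing $\delta$, the function $D$ is defined and analytic, and
\begin{equation}\label{expD}
D(\lambda,\zeta)=d_0(\lambda)+d_1(\lambda)\zeta+O(|\zeta|^2)
\end{equation}
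uniformly, with analytic $d_0$ and $d_1$.

For real $\lambda$ and small $\zeta<0$, the function $\theta\mapsto\cD(e^\theta,e^\theta\lambda,e^{2\theta}\zeta)$ is analytic in $|\theta|<2\vartheta$. By (\ref{DM}) it is constant for real $\theta$, and hence it is constant. From here on we take $Z=1$ and $U=\lambda$ in $M$, $\cW$ and $\Phi$. We have shown that
\begin{equation}\label{Dphys}
D(\lambda,\zeta)=1-\langle\Phi,M^{-1}\Phi\rangle
\end{equation}
for real $\lambda$ and $\zeta<0$. By the identity theorem, (\ref{Dphys}) holds for $\im\zeta>0$ as well.

Let $\lambda<\lambda_c$ be close to $\lambda_c$, let $\zeta=2E(\lambda)+1$, and let $\psi>0$ be the ground state. Then $M\psi=\langle\Phi,\psi\rangle\Phi$ with $\langle\Phi,\psi\rangle>0$. Therefore
\begin{equation}\label{zero}
D(\lambda,2E(\lambda)+1)=0 .
\end{equation}
Letting $\lambda\uparrow\lambda_c$ we find $d_0(\lambda_c)=0$.

Now take $\lambda=\lambda_c$ and let $\zeta\uparrow0$. Then $q$ converges to $q_0=(1+\cW T_0)^{-1}\hat\varphi$. By (\ref{fesh}) and (\ref{expT}) the functions $\Psi_\zeta=M^{-1}\Phi$ do not spread: they converge in $L^2$ to
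\begin{equation}\label{Psi0}
\Psi_0=Jw_0-\lambda_c\Lambda^{-1}Bw_0,\qquad w_0=G_0sq_0 .
\end{equation}
Moreover $\langle\Phi,\Psi_0\rangle=1-d_0(\lambda_c)=1$, and
\[
(2H(\lambda_c)+1)\Psi_\zeta=\zeta\Psi_\zeta+\bigl(1-\langle\Phi,\Psi_\zeta\rangle\bigr)\Phi\to0 .
\]
So the convergence holds in the graph norm, and $\Psi_0$ is a ground state of $H(\lambda_c)$. By F2 it is positive. This proves (a), with $\psi_c=\Psi_0/\|\Psi_0\|$.

Differentiating (\ref{Dphys}) at $\lambda=\lambda_c$, $\zeta<0$ gives $\partial_\lambda D=2\langle\Psi_\zeta,V\Psi_\zeta\rangle$ and $\partial_\zeta D=-\|\Psi_\zeta\|^2$. By Cauchy's estimates we may differentiate (\ref{expD}) in any smaller sector. Letting $\zeta\uparrow0$ identifies $d_0'(\lambda_c)$ and $d_1(\lambda_c)$, and we obtain
\begin{equation}\label{Dlin}
D=\|\Psi_0\|^2(2e_1t-\zeta)+O(|t|^2+|\zeta|^2),\qquad \partial_\zeta D=-\|\Psi_0\|^2+O(|t|+|\zeta|).
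\end{equation}
Let $t$ be small with $-\vartheta/4<\arg t<5\pi/4$. For a small fixed $\varepsilon>0$, the disc $|\zeta-2e_1t|\le\varepsilon|t|$ lies in such a smaller sector. By Rouch\'e's theorem, $D(\lambda,\cdot)$ has exactly one zero $\zeta(\lambda)$ in this disc. It is simple, analytic in $\lambda$, and equal to $2e_1t+O(|t|^2)$. For $\arg t=\pi$, (\ref{zero}) and (\ref{Dlin}) show that $2E(\lambda)+1$ lies in the disc, so it equals $\zeta(\lambda)$. Schwarz reflection in the ray $\arg t=\pi$ completes the proof of (b).

Removing the term of rank one from (\ref{Dphys}) gives
\begin{equation}\label{res}
\langle\Phi,(H(\lambda)-z)^{-1}\Phi\rangle=2\,\frac{1-D(\lambda,2z+1)}{D(\lambda,2z+1)},
\end{equation}
and (c) follows.
\end{proof}

\begin{lemma}\label{inv}
At $(Z,U,\zeta)=(1,\lambda_c,0)$ the operator $1+\cW T_0$ is invertible.
\end{lemma}

\begin{proof}
The operator $T_0$ is compact by Lemma~\ref{coul}, so it suffices to prove injectivity. Let $q+\cW T_0q=0$ and $w=G_0sq$. By Lemma~\ref{sect} the function $w$ is square integrable, so $w\in H^1_0$, and $Lw=0$. The function $\Psi$ given by (\ref{fesh}) solves $M\Psi=0$. Thus
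\[
\langle\Psi,(2H(\lambda_c)+1)\Psi\rangle+|\langle\Phi,\Psi\rangle|^2=0 .
\]
Both terms are nonnegative. If $\Psi\ne0$, it is a ground state orthogonal to the positive function $\Phi$, which contradicts F2. Hence $w=0$ and $q=0$.
\end{proof}

\section{The Width of the Level}\label{sec5}

Let $O_0$ and $F_0$ be the Coulomb functions for $\gamma=\gamma_c$ and $k=0$. Define
\begin{equation}\label{Ab}
b=\pi\gamma_c\sqrt{2/e_1},\qquad A=\lim_{|x|\to\infty}\frac{\sqrt{4\pi}\,|x|}{O_0(|x|)}\int\varphi(y)\psi_c(y,x)\,dy .
\end{equation}
Lemma~\ref{pos} below shows that the limit exists and that $0<A<\infty$.

\begin{theorem}\label{width}
(a) For $t\to0$ with $\arg t=0$,
\begin{equation}\label{gamow}
\im E(\lambda_c+t)=-2\pi\gamma_cA^2\,e^{-b/\sqrt t}\,\bigl(1+o(1)\bigr).
\end{equation}

(b) There is $\delta>0$ such that for real $\lambda$ with $|\lambda-\lambda_c|<\delta$ the operator $H(\lambda)$ has no eigenfunction in $\cH$ with an eigenvalue in $(-1/2,-1/2+\delta)$.
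\end{theorem}

\begin{proof}
Let $\lambda$ be real and near $\lambda_c$, let $\gamma=\lambda-1$, and let $k$ be small and in the closed first quadrant. By Lemmas~\ref{coul}(b) and \ref{inv}, the operator $1+\cW T_{k^2}$ is invertible, and $q$ in (\ref{defD}) is continuous in $(\lambda,k)$. Equations (\ref{DM}) and (\ref{Dphys}) thus extend to real $k>0$ and give $D(\lambda,k^2)=1-\langle\hat\varphi,Tq\rangle$, where $T=T_{k^2}$. Since $\hat\varphi=q+\cW Tq$, we have
\[
\langle\hat\varphi,Tq\rangle=\langle q,Tq\rangle+\langle\cW Tq,Tq\rangle .
\]
The last term is real. By (\ref{gam}), the imaginary part of $T$ has the kernel $\beta\,s(r)F(r)F(r')s(r')$. Therefore
\begin{equation}\label{imD}
\im D(\lambda,k^2)=-\beta\,|m(\lambda,k)|^2,\qquad m(\lambda,k)=\int_0^\infty Fsq\,dr .
\end{equation}
By Lemmas~\ref{amp} and \ref{pos} below,
\begin{equation}\label{mlim}
|m(\lambda,k)|^2\to2A^2\|\Psi_0\|^2>0\qquad\text{as }\lambda\to\lambda_c,\ k\downarrow0 .
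\end{equation}

For $t>0$ write $\zeta(\lambda)=k^2+i\xi$ with $k>0$ and $\xi$ real. Then $k^2=2e_1t+O(t^2)$ and $\xi=O(t^2)$. Integrating $\partial_\zeta D$ from $k^2$ to $\zeta(\lambda)$ and using (\ref{Dlin}), we get
\[
0=D(\lambda,k^2)-i\xi\bigl(\|\Psi_0\|^2+O(t)\bigr).
\]
The imaginary part of this equation gives $\xi=-2A^2\beta\,(1+o(1))$. Since $2\pi\gamma/k=b/\sqrt t+O(\sqrt t)$ and $\im E=\xi/2$, this is (\ref{gamow}).

To prove (b), let $\psi\in\cH$ be an eigenfunction with the eigenvalue $(k^2-1)/2$, where $k>0$ is small. If $\langle\Phi,\psi\rangle\neq0$, the left side of (\ref{res}) is unbounded near the eigenvalue. Then $D(\lambda,k^2)=0$, in contradiction with (\ref{imD}) and (\ref{mlim}). If $\langle\Phi,\psi\rangle=0$, then $M\psi=0$, and (\ref{fesh}) gives a nonzero $w\in H_0^1$ with $Lw=0$. For $\varepsilon>0$,
\[
sw=-T_{k^2+i\varepsilon}\cW sw-i\varepsilon\,sG_{k^2+i\varepsilon}w .
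\]
The operator $L_0$ has no eigenvalues. By the spectral theorem, $\varepsilon G_{k^2+i\varepsilon}w\to0$ in the form norm of $L_0$, so the last term tends to zero. Hence $(1+T\cW)sw=0$. But $1+T\cW$ is invertible together with $1+\cW T$. So $w=0$, a contradiction.
\end{proof}

It remains to prove (\ref{mlim}). The function $F$ grows under the barrier, so the convergence of $q$ in $L^2$ is not enough. We show that $q$ decays under the barrier at the matching rate, uniformly in $k$.

\begin{lemma}\label{amp}
The function $F_0sq_0$ is integrable, and $m(\lambda,k)\to m_0:=\int_0^\infty F_0sq_0\,dr$ as $\lambda\to\lambda_c$ and $k\downarrow0$.
\end{lemma}

\begin{proof}
For small $k>0$, (\ref{gam}) shows that $\ln\omega$ is the sum of a uniformly bounded function and a function $g$ admissible in Lemma~\ref{red}(b). Hence $\|\omega\cW\omega^{-1}\|\le C$. It also shows that $\omega(r)\le\exp(\sqrt{8\gamma r}+kr)$, whence $\|\omega\hat\varphi\|\le C$. By (\ref{ker}) the kernel of $\omega T\omega^{-1}$ is dominated by $\sqrt r\,s(r)\sqrt{r'}s(r')$. We can therefore fix $R$, independently of $\lambda$ and $k$, such that
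\[
\|\omega\cW\omega^{-1}\|\;\|\omega T\omega^{-1}\chi_{\{r>R\}}\|\le\tfrac12 .
\]
The norm $\|\omega q\|$ is finite because $\omega$ is bounded for each $k>0$. From $q=\hat\varphi-\cW Tq$ we obtain
\[
\|\omega q\|\le C+C\,\omega(R)\|q\|+\tfrac12\|\omega q\|.
\]
So $\|\omega q\|$ is uniformly bounded. We know that $q\to q_0$ in $L^2$ and $\omega\to1/O_0$ locally uniformly. It follows that $q_0/O_0\in L^2$ and that $\omega q\to q_0/O_0$ weakly. On the other hand, $|sF/\omega|\le rs\in L^2$, so $sF/\omega\to sF_0O_0$ in norm by dominated convergence. Pairing the two limits proves the lemma.
\end{proof}

The last step is to show that the decay amplitude does not vanish. We average $\ln\psi_c$ over the inner electron, in the spirit of the lower bounds obtained from Jensen's inequality in \cite{cs}.

\begin{lemma}\label{pos}
The limit $A$ in (\ref{Ab}) exists, $m_0=\sqrt2\,A\,\|\Psi_0\|$, and $A>0$.
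\end{lemma}

\begin{proof}
From $w_0=G_0sq_0$ we have
\[
\frac{w_0(r)}{O_0(r)}=\int_0^rF_0sq_0\,dr'+\frac{F_0(r)}{O_0(r)}\int_r^\infty O_0sq_0\,dr' .
\]
The ratio $F_0/O_0=\int_0^rO_0^{-2}$ increases, so the last term is bounded by $\int_r^\infty|F_0sq_0|\,dr'$. Thus $w_0/O_0\to m_0$. Let $\chi(r)=\int\varphi(y)\Psi_0(y,x)\,dy$, where $r=|x|$. The second term of $\Psi_0$ in (\ref{Psi0}) lies in the range of $Q$ and does not contribute to $\chi$. The definition of $J$ gives
\[
\sqrt{4\pi}\,r\chi(r)=2^{-1/2}w_0(r)+O(re^{-r}).
\]
Since $O_0(r)\ge\exp(-\sqrt{8\gamma_cr})$, the first two statements follow.

Put $\ell(y,x)=\ln\bigl(\Psi_0(y,x)/\varphi(y)\bigr)$. By F3 this function has a bounded gradient. In the sense of distributions, the Schr\"odinger equation for $\Psi_0$ reads
\[
-\varphi^{-2}\nabla_y\cdot(\varphi^2\nabla_y\ell)-|\nabla_y\ell|^2-\Delta_x\ell-|\nabla_x\ell|^2+\frac{2\lambda_c}{|x-y|}-\frac2{|x|}=0 .
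\]
We integrate it against $\varphi(y)^2dy$. The first term drops out, because $\nabla\ell$ is bounded and $\varphi$ decays exponentially. Let $\Theta(x)=\int\varphi(y)^2\ell(y,x)\,dy$, a radial Lipschitz function. Using $v\le1/r$ and the Schwarz inequality we find
\[
-\Delta\Theta-|\nabla\Theta|^2+2\gamma_c/r\ge0 .
\]
This means that the positive function $p(r)=re^{\Theta(r)}$ satisfies $-p''+(2\gamma_c/r)p\ge0$. Since $O_0$ solves the corresponding equation and tends to zero, the maximum principle gives $p\ge cO_0$ on $[1,\infty)$, with $c=p(1)/O_0(1)>0$. By Jensen's inequality,
\[
\chi(r)=\int\varphi^2e^{\ell}\,dy\ge e^{\Theta(r)}\ge c\,O_0(r)/r\qquad(r\ge1).
\]
Hence $A>0$.
\end{proof}

\section{The Singularity and the $1/Z$ Expansion}\label{sec6}

\begin{theorem}\label{main}
The function $E$ is infinitely differentiable on $[0,\lambda_c]$. Its Taylor coefficients $e_n=E^{(n)}(\lambda_c-0)/n!$ satisfy
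\begin{equation}\label{en}
e_n=-4\gamma_cA^2\,(2n-1)!\;b^{-2n}\,\bigl(1+o(1)\bigr),\qquad n\to\infty,
\end{equation}
where $A,b>0$ are given by (\ref{Ab}). In particular, $E$ has no analytic continuation from the left to a neighborhood of $\lambda_c$. Nor is it the sum of a convergent series in fractional powers $(\lambda_c-\lambda)^{j/p}$, for any fixed integer $p$.
\end{theorem}

\begin{proof}
Decrease $\rho$ in Theorem~\ref{cont} slightly and apply Cauchy's formula in the disc $|t|<\rho$ cut along $[0,\rho]$. The function $E$ is bounded near $t=0$, and its values on the two sides of the cut are complex conjugate. Therefore
\begin{equation}\label{disp}
E(\lambda_c+t)=\frac1\pi\int_0^\rho\frac{\im E(\lambda_c+\tau)}{\tau-t}\,d\tau+f(t),
\end{equation}
where $f$ is analytic in $|t|<\rho$ and has Taylor coefficients $O(\rho^{-n})$. By (\ref{gamow}) the numerator vanishes to infinite order at $\tau=0$. So (\ref{disp}) can be differentiated any number of times for $-\rho<t\le0$, and
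\[
e_n=\frac1\pi\int_0^\rho\im E(\lambda_c+\tau)\,\tau^{-n-1}d\tau+O(\rho^{-n}).
\]
We have $\int_0^\infty e^{-b/\sqrt\tau}\tau^{-n-1}d\tau=2\,(2n-1)!\,b^{-2n}$. For any fixed $\tau_0>0$, the region $\tau\ge\tau_0$ contributes only $O(\tau_0^{-n})$ to either integral. Thus (\ref{gamow}) implies (\ref{en}), and the Taylor series has radius of convergence zero. Finally, a convergent series in fractional powers with a smooth sum contains only nonnegative integer powers, so its sum would be analytic.
\end{proof}

We turn to the coefficients $a_n$ of the $1/Z$ expansion. Put
\[
\kappa=3\bigl(b^2/4\lambda_c\bigr)^{1/3}.
\]
For orientation, the numerical values $\lambda_c\approx1.09766$ and $e_1\approx0.245$ \cite{estienne} give $b\approx0.88$ and $\kappa\approx1.68$.

\begin{theorem}\label{oneZ}
(a) The radius of convergence of $\sum a_n\lambda^n$ is at most $\lambda_c$. More precisely,
\begin{equation}\label{limsup}
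\limsup_{n\to\infty}\,n^{-1/3}\ln\bigl(|a_n|\lambda_c^n\bigr)\ge-\kappa .
\end{equation}

(b) Assume that $E$ continues analytically to a neighborhood of $\{|\lambda|\le\lambda_c\}\setminus\{\lambda_c\}$. Then
\begin{equation}\label{an}
a_n=-\frac{2\gamma_cA^2}{\lambda_c^{\,n+1}}\sqrt{\frac{8\pi}{3b}}\,\Bigl(\frac{b\lambda_c}{2n}\Bigr)^{5/6}e^{-\kappa n^{1/3}}\,\bigl(1+o(1)\bigr).
\end{equation}
\end{theorem}

\noindent\emph{Remark.} Part (a) is unconditional, and it rules out a decay of $|a_n|\lambda_c^n$ like $n^pe^{-c\sqrt n}$. The assumption in (b) is supported by the computations in \cite{baker}, but we have not proved it.

\begin{proof}
(a) If (\ref{limsup}) fails, there is $c>\kappa$ such that $\sum_n|a_n|\lambda_c^ne^{cn^{1/3}}<\infty$. The series then converges with all its derivatives for $|\lambda|\le\lambda_c$. By F1 its sum equals $E$ on $[0,\lambda_c]$. Hence
\[
|e_j|\le\frac{\lambda_c^{-j}}{j!}\sum_nn^j|a_n|\lambda_c^n\le\frac{C\lambda_c^{-j}}{j!}\sup_{n\geq 0}n^je^{-cn^{1/3}}\le\frac{C\lambda_c^{-j}}{j!}\Bigl(\frac{3j}{ec}\Bigr)^{3j}.
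\]
By Stirling's formula, $\limsup_j j^{-2}|e_j|^{1/j}\le27/(e^2\lambda_cc^3)$. By (\ref{en}) this limit equals $4/(e^2b^2)$. So $c\le\kappa$, a contradiction.

(b) By the assumption and Theorem~\ref{cont}, $E$ is analytic in a disc of some radius $\lambda_c+\rho'$, cut along $[\lambda_c,\lambda_c+\rho']$. Cauchy's formula gives
\[
a_n=\frac1\pi\int_0^{\rho'}\frac{\im E(\lambda_c+\tau)}{(\lambda_c+\tau)^{n+1}}\,d\tau+O\bigl((\lambda_c+\rho')^{-n}\bigr).
\]
We insert (\ref{gamow}) and use Laplace's method. The function $b\tau^{-1/2}+n\tau/\lambda_c$ attains its minimum $\kappa n^{1/3}$ at $\tau_n=(b\lambda_c/2n)^{2/3}$, where its second derivative is $\frac34b\tau_n^{-5/2}$. Since $n\tau_n^2\to0$, the factor $(1+\tau/\lambda_c)^{-n-1}$ may be replaced by $e^{-n\tau/\lambda_c}$. This yields (\ref{an}).
\end{proof}

\section{Conclusions}\label{sec7}

The Coulomb barrier that keeps the ground state from spreading also fixes the analytic behavior of its energy. At the critical charge the energy is smooth, and its Taylor series diverges at the rate set by the Gamow factor. At slightly smaller charges the level is a resonance of nonzero width. The $1/Z$ expansion therefore cannot converge beyond $\lambda_c$.

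Two questions are left open. First, our analysis is local, so it does not exclude complex singularities closer to the origin. To prove that the radius of convergence equals $\lambda_c$ one would have to rule these out. Second, we have treated two electrons and an infinitely heavy nucleus. A finite nuclear mass would require a different reduction in Sec.~\ref{sec2}. With three or more electrons one would also need a substitute for Lemma~\ref{pos}, which rests on the positivity of the ground state.

\end{document}
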